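\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\eps{\varepsilon}
\newcommand\Span{{\operatorname{span}}}
\newcommand\rank{{\operatorname{rank}}}
\newcommand\CT{{\mathcal T}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The smoothed growth factor of Gaussian elimination]{Random matrices: overcrowding and the smoothed growth factor of Gaussian elimination}
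\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture of Sankar, Spielman and Teng that a small random perturbation makes the growth factor of Gaussian elimination with partial pivoting polynomial. For noise of size $\sigma\in[1/n,1]$, we show that the smoothed growth factor is $\sigma^{-\Theta(\log\log n)}$ up to a power of $n$. The lower bound holds at every point of a ball around an orthogonal matrix. The upper bound holds for all subgaussian noise and follows from overcrowding estimates for singular values.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overcrowding under arbitrary perturbation}

Let $M$ be an $n\times n$ matrix whose entries are iid copies of a real random variable $\xi$. We assume throughout that $\xi$ has mean zero and variance one, and that for some $K_0>0$
\begin{equation}\label{eqn:xi}
\P(|\xi|>t)\le 2\exp(-t^2/K_0^2)\quad\mbox{for all } t>0.
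\end{equation}
We write $s_1\ge\dots\ge s_n$ for singular values.

The study of the small singular values of $M$ began with the work of von Neumann and Goldstine \cite{vNG} on rounding errors in Gaussian elimination. In smoothed analysis one considers instead $F+\sigma M$, where $F$ is an arbitrary input and $\sigma$ is the noise level. For gaussian $\xi$, Sankar, Spielman and Teng \cite{SST} bounded the least singular value of this matrix from below, uniformly in $F$. Having many small singular values is much less likely than having one. This was shown by Szarek \cite{Szarek} for centered gaussian matrices, and by Nguyen \cite{Ng} for general entries and arbitrary shifts. (For the opposite tail see \cite{PF}.) One of Nguyen's estimates reads as follows.

\begin{theorem}\label{theorem:Ng}
Suppose that $\xi$ is bounded. There are $c_1,c_2,k_0>0$, depending on $\xi$, such that for every deterministic $F$ and every $k_0<k\le n$,
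$$\P\Big(s_{n-k+1}(M+F)\le \frac{c_1k}{\sqrt n}\Big)\le n^ke^{-c_2k^2}.$$
\end{theorem}

In this paper we return to the algorithm behind these questions. We will see that the exponent $k^2$ governs its behavior on perturbed inputs.

\subsection{Gaussian elimination with partial pivoting}

At step $k$, the algorithm selects, among the rows not selected before, one whose $k$-th entry has the largest absolute value. This entry is the $k$-th \emph{pivot}. The row is swapped into position $k$, and multiples of it are subtracted from the remaining rows to clear their $k$-th entries. Unless we say otherwise, ties go to the topmost row. If the pivot is zero, nothing is subtracted. Let $A^{(k)}$ be the matrix obtained from $A$ after $k$ steps, in exact arithmetic. The \emph{growth factor} is
$$g(A)=\max_{0\le k<n}\|A^{(k)}\|_{\max}/\|A\|_{\max},$$
with $g(0)=1$. In Wilkinson's error analysis \cite{W}, the number of bits which the algorithm may lose is $\log_2g(A)+O(\log n)$. The worst case is $g(A)=2^{n-1}$, but large growth is very rarely observed; see Trefethen and Schreiber \cite{TS}.

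The explanation proposed by Sankar, Spielman and Teng \cite{SST,ST} is that large growth does not survive noise. They conjectured a rapidly decaying tail beyond a polynomial threshold. We state only the following weak form.\footnote{This should not be confused with the conjecture of Spielman and Teng on the least singular value of sign matrices, for which see \cite{HC}.}

\begin{conjecture}\label{conj}
Let $\xi$ be gaussian. There is a constant $C$ such that for all $n\ge2$, all $F$ with $\|F\|\le1$ and all $0<\sigma\le1$,
$$\P\big(g(F+\sigma M)>(n/\sigma)^C\big)\le 1/2.$$
\end{conjecture}

The corresponding statement for elimination \emph{without} pivoting is proved in \cite{SST}. With pivoting, the relevant submatrices are chosen after looking at the noise. The best general bound that we know of is from Sankar's thesis \cite{Sankar}.

\begin{theorem}\label{theorem:Sankar}
In the setting of Conjecture \ref{conj}, $g(F+\sigma M)\le (n/\sigma)^{O(\log n)}$ with probability tending to one.
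\end{theorem}

The centered case was settled by Huang and Tikhomirov \cite{HT}, who also asked whether their result extends to the smoothed setting.

\begin{theorem}\label{theorem:HT}
If $\xi$ is gaussian, then $g(M)\le n^{O(1)}$ with probability tending to one.
\end{theorem}

\subsection{The smoothed growth factor}

We show that Conjecture \ref{conj} is false. In fact there are perfectly conditioned inputs for which no small perturbation helps, whether random or not.

\begin{theorem}[the lower bound]\label{theorem:lower}
There are absolute constants $c,\delta_0>0$ with the following property. For all $0<\delta\le\delta_0$ and $n\ge1/\delta$ there is an $n\times n$ orthogonal matrix $Q$ such that every real matrix $A$ with $\|A-Q\|_{\max}\le\delta$ has a pivot of absolute value at least $2\delta^{-c\log\log(1/\delta)}$, however ties are broken. In particular,
$$g(A)\ge\delta^{-c\log\log(1/\delta)}.$$
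\end{theorem}

The double logarithm is the correct order.

\begin{theorem}[the upper bound]\label{theorem:upper}
Let $\xi$ be as in \eqref{eqn:xi}. For every $D>0$ there is $C=C(D,K_0)$ such that for all $n\ge3$, all $F$ with $\|F\|\le1$ and all $0<\sigma\le1$,
$$\P\big(g(F+\sigma M)>n^C\sigma^{-C\log\log n}\big)\le n^{-D}.$$
\end{theorem}

This replaces the exponent $\log n$ of Theorem \ref{theorem:Sankar} by $\log\log n$, and it contains Theorem \ref{theorem:HT} as the case $F=0$, $\sigma=1$. It also allows discrete noise, such as random signs.

To combine the two results, let $g(n,\sigma)$ be the supremum over $\|F\|\le1$ of the smallest median of $g(F+\sigma M)$.

\begin{corollary}\label{cor:main}
Let $\xi$ be as in \eqref{eqn:xi}. There are $c,C>0$ such that the following hold.
\begin{itemize}
\item For all large $n$ and all $1/n\le\sigma\le1$,
\begin{equation}\label{eqn:main}
n^{-1}\sigma^{-c\log\log n}\le g(n,\sigma)\le n^C\sigma^{-C\log\log n}.
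\end{equation}
\item For every fixed $\alpha>0$ we have $g(n,n^{-\alpha})=n^{\Theta_\alpha(\log\log n)}$. Moreover, there are orthogonal matrices $Q_n$ with
$$\P\big(g(Q_n+n^{-\alpha}M)\ge n^{c\min(\alpha,1)\log\log n}\big)\to1.$$
\item For $\sigma_n\in(0,1]$, the sequence $g(n,\sigma_n)$ is bounded by a power of $n$ if and only if $\log(1/\sigma_n)=O(\log n/\log\log n)$.
\end{itemize}
\end{corollary}

Thus, for polynomially small noise, the loss allowed by Wilkinson's bound is $\Theta(\log n\log\log n)$ bits. These are asymptotic statements. Our constant $c$ is small, and we make no claim about matrices of practical size.

\subsection{Proof method and presentation}

The following heuristic explains the double logarithm. By Theorem \ref{theorem:Ng}, a fixed submatrix has $k$ abnormally small singular values with probability about $e^{-ck^2}$. In $m$ steps, the algorithm chooses among at most $n^m$ submatrices. So $m$ steps can produce about $\sqrt{m\log n}$ such singular values, and no more. The same may then happen again inside the space of these exceptional directions. Starting from $n$, one can take square roots about $\log\log n$ times.

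The proof of Theorem \ref{theorem:upper} makes this count rigorous. Recursions over the pivot blocks, with a union bound over the recently selected rows, come from \cite{Sankar,HT}, and intermediate singular values are central in \cite{HT}. We run the recursion at the full speed which overcrowding permits, and treat the last $O(\log n)$ steps by the worst-case bound.

The main new point is that partial pivoting can be forced to use all of this freedom. We start from Wilkinson's example, made orthogonal by a QR factorization as in Barlow and Zha \cite{BZ}. It multiplies the entries by a large factor $1/\eps$, but it multiplies their relative errors by the same factor. For this reason one cannot simply compose many copies. To remove the errors, we replace each row by a cluster of nearby rows lying on a parabola. By picking the largest entry in a cluster, the algorithm measures one linear function of the error, and the row it picks carries the matching correction. About $J^2\log(1/\eps)$ such steps amplify a block of size $J$ and return it almost as accurate as it was. That pivoting can be made to carry out computations on exact inputs was shown by Vavasis \cite{Vavasis}.

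Section \ref{section:lemmas} collects some standard facts. Theorems \ref{theorem:lower} and \ref{theorem:upper} are proved in Sections \ref{section:lower} and \ref{section:upper}, which are independent of each other. Corollary \ref{cor:main} is deduced in Section \ref{section:cor}.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, and $\|\cdot\|_{\max}$ for the largest absolute value of an entry. The submatrix of $A$ with rows $I$ and columns $I'$ is $A_{I,I'}$, and $[k]=\{1,\dots,k\}$. Rows are identified with vectors, and $x\cdot y$ is the inner product. The constants $c,C>0$ may change from line to line.

\section{Some supporting lemmas}\label{section:lemmas}

We also apply the algorithm to matrices with $r$ columns and at least $r$ rows, in which case it has $r$ steps. A \emph{run} is an execution with an arbitrary resolution of ties.

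\begin{fact}\label{fact:schur}
Let $G$ be an invertible $r\times r$ matrix with columns $g_1,\dots,g_r$. Consider a run on $HG$ whose first $k$ pivots are nonzero.
\begin{enumerate}[(i)]
\item For each $j>k$ there is a unique $x\in g_j+\Span(g_1,\dots,g_k)$ orthogonal to the $k$ selected rows of $H$. After $k$ steps, the $j$-th column agrees with $Hx$ on the remaining rows.
\item Let $T$ be invertible and upper triangular. If all pivots of the run are nonzero, then the same selections form a run on $HGT$, with the $i$-th pivot multiplied by $T_{ii}$. If all runs on $HG$ have nonzero pivots, every run on $HGT$ arises in this way.
\end{enumerate}
\end{fact}

\begin{proof}(of Fact \ref{fact:schur}) Part (i) is the formula for the Schur complement. For (ii), use induction on $i$: replacing $G$ by $GT$ multiplies the vector $x$ belonging to $k=i-1$, $j=i$ by $T_{ii}$.
\end{proof}

The remaining facts are needed only for the upper bound. If $H$ has $p$ columns, let $s_1(H)\ge\dots\ge s_p(H)\ge0$ be the square roots of the eigenvalues of $H^TH$. For an integer $q\ge0$ put
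$$\tau_q(H)=\Big(\sum_{1\le j\le p-q}s_j(H)^{-2}\Big)^{1/2}\in[0,\infty].$$
This measures the inverse of $H$ after the $q$ worst directions have been discarded. If $H$ has $k-m$ rows and $k$ columns, then
\begin{equation}\label{eqn:transpose}
\tau_{m+q}(H)=\tau_q(H^T).
\end{equation}

\begin{fact}\label{fact:tau}
If $\rank(I-NH)\le q$, then $\tau_q(H)\le\|N\|_{HS}$. Conversely, if $\tau_q(H)<\infty$, there are a matrix $N$ with $\|N\|_{HS}=\tau_q(H)$ and a matrix $V$ with $\min(p,q)$ orthonormal columns such that $NH=I-VV^T$.
\end{fact}

\begin{proof}(of Fact \ref{fact:tau}) We may assume $q<p$. Let the columns of $W$ be $p-q$ orthonormal vectors in the kernel of $I-NH$. Then $W^TN$ is a left inverse of $HW$, so $\|N\|_{HS}^2\ge\sum_js_j(HW)^{-2}\ge\tau_q(H)^2$. For the converse, truncate the singular value decomposition of $H$.
\end{proof}

\begin{fact}\label{fact:volume}
For every subspace $E\subset\R^m$ of dimension $k$ there are a set $I\subset[m]$ of size $k$ and vectors $y^{(i)}\in E$, $i\in I$, such that $\|y^{(i)}\|\le\sqrt m$ and $y^{(i)}$ agrees with the $i$-th coordinate vector on $I$.
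\end{fact}

Indeed, take for $I$ the rows of a largest $k\times k$ minor of a basis matrix. By Cramer's rule all entries of the $y^{(i)}$ are then at most one in absolute value.

\begin{lemma}\label{lemma:smallball}
Let $X$ be a vector of iid copies of $\xi$, and let $P$ be an orthogonal projection of rank $k\ge1$. There is $c=c(K_0)>0$ such that
$$\sup_y\P(\|PX-y\|\le1/2)\le e^{-ck}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:smallball}) Rudelson and Vershynin \cite[Corollary 2.4]{RV} show that $\P(\|PX-y\|<\sqrt k/2)\le2e^{-ck}$. This suffices for large $k$. For bounded $k$, apply the Paley--Zygmund inequality to $(v\cdot X-v\cdot y)^2$, where $v$ is a unit vector in the range of $P$. It bounds the probability by $1-c$.
\end{proof}

\section{A ball of matrices with large growth: proof of Theorem \ref{theorem:lower}}\label{section:lower}

This section is deterministic, and all implied constants are absolute.

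\subsection{The inductive statement}

Let $\ell$ be a sufficiently large integer, and set
$$\eps=\frac1{(3/2)^\ell-1},\qquad r_0=1,\qquad r_\nu=r_{\nu-1}+\ell\,\frac{r_{\nu-1}(r_{\nu-1}+1)}2.$$
Since $r_\nu\le2\ell r_{\nu-1}^2$, we have $2\ell r_\nu\le(2\ell)^{2^\nu}$. Let $S$ be the largest integer with $(2\ell)^{2^S}\le1/\eps$. As $\ell=O(\log(1/\eps))$,
\begin{equation}\label{eqn:S}
S\ge\log\log(1/\eps),\qquad r_S\le\eps^{-1},\qquad r_1\cdots r_S\le\eps^{-2},\qquad 2^S\le\eps^{-1}.
\end{equation}
For $0\le\nu\le S$ define three tolerances
$$\rho_\nu=\frac{\eps^{100}}{(r_1\cdots r_\nu)^3},\qquad \delta_\nu=2^{-\nu}\eps^{212},\qquad \eta_\nu=2^{-\nu}\eps^2.$$
By \eqref{eqn:S} they satisfy
\begin{equation}\label{eqn:tol}
\eps^{106}\le\rho_\nu\le\eps^{100},\qquad \eps^{213}\le\delta_\nu\le\rho_\nu^2,\qquad \eps^3\le\eta_\nu\le\eps^2.
\end{equation}

\begin{definition}
Let $F$ have $r_\nu$ columns. A \emph{$\nu$-perturbation} of $F$ is a matrix $\tilde F(I+Z)$, where $\|Z\|\le\rho_\nu$, and $\tilde F$ is obtained from $F$ by moving each row a distance at most $\delta_\nu$, appending any number of rows of norm at most $\eta_\nu$, and permuting the rows.
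\end{definition}

The error $Z$ is common to all rows and may be far larger than the individual errors. This is what will allow the algorithm to measure it.

\begin{proposition}\label{prop:induction}
For every $0\le\nu\le S$ there is a matrix $F_\nu$ with $r_\nu$ columns and at most $1+3\nu\eps^{-5}$ rows, each of norm at most $3/2$, with the following property. In every run on every $\nu$-perturbation of $F_\nu$, all $r_\nu$ pivots are nonzero, and the last one has absolute value at least $\eps^{-\nu/2}/2$.
\end{proposition}

\begin{proof}(of Theorem \ref{theorem:lower}, assuming Proposition \ref{prop:induction}) Take the largest $\ell$ with $\eps^{220}\ge\delta$. Then $\delta>(\eps/2)^{220}$, and $\ell$ is large if $\delta$ is small. The matrix $F_S$ has $r=r_S$ columns and at most $\eps^{-6}\le n$ rows. It has rank $r$, since its own pivots are nonzero. Append zero rows to obtain an $n\times r$ matrix $F$. Write $F=Q_1T_1$, where $Q_1$ has orthonormal columns and $T_1$ is upper triangular. Then $\|T_1\|=\|F\|\le\frac32\eps^{-3}$. Let $Q$ be an orthogonal matrix whose first $r$ columns are $Q_1$.

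Suppose that $\|A-Q\|_{\max}\le\delta$, and let $A_1$ consist of the first $r$ columns of $A$. Each row of $A_1T_1-F=(A_1-Q_1)T_1$ has norm at most $\sqrt r\,\delta\|T_1\|\le\eps^{216}$. So $A_1T_1$ is an $S$-perturbation of $F_S$. By Fact \ref{fact:schur}(ii), the $r$-th pivot of $A$ has absolute value at least
$$\frac{\eps^{-S/2}}{2\|T_1\|}\ge\frac13\eps^{3-S/2}.$$
By \eqref{eqn:S} this is at least $2\delta^{-c\log\log(1/\delta)}$. Finally, $\|A\|_{\max}\le2$.
\end{proof}

For $\nu=0$ the proposition holds with $F_0=(1)$. In the rest of this section we assume that $F_{\nu-1}$ has been constructed, and we abbreviate
$$J=r_{\nu-1},\qquad r=r_\nu,\qquad m=r-J,\qquad \rho=\rho_\nu.$$
We will use $\ell<r\le1/\eps$ and \eqref{eqn:tol} without further comment.

\subsection{The construction}

Index the first $m$ coordinates of $\R^r$, in lexicographic order, by the triples
$$i=(a,b,k),\qquad 1\le b\le a\le J,\quad 1\le k\le\ell,$$
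and call their unit vectors $e_i$. The $\ell$ coordinates with given $(a,b)$ form a \emph{chain}, whose indicator vector is $\mathbf 1_{ab}$. The last $J$ coordinates are the \emph{outputs}. Their unit vectors $o_1,\dots,o_J$ are the columns of an $r\times J$ matrix $\iota$. Put
$$u_{ab}=o_b+\eps o_a\quad(a>b),\qquad u_{bb}=o_b.$$
Let $L$ be the unit lower triangular matrix whose first $m$ columns are
$$l_{(a,b,k)}=e_{(a,b,k)}-\frac12\sum_{k'>k}e_{(a,b,k')}-\frac12u_{ab},$$
and whose last $J$ columns are $o_1,\dots,o_J$. Each chain is a copy of Wilkinson's example with multipliers $-1/2$. Define
$$c_k=\eps(3/2)^{k-1},\qquad h_k=\frac12(3/2)^{\ell-k},\qquad \mu_k=\frac{c_k}{\eps h_k}\le\frac2\eps.$$
Summing geometric series gives
\begin{equation}\label{eqn:chain}
\sum_{k=1}^\ell c_k=2,\qquad \sum_{k=1}^\ell c_k\,l_{(a,b,k)}=\eps\mathbf 1_{ab}-u_{ab}.
\end{equation}
Let $\Pi$ consist of the last $J$ rows $\pi_1,\dots,\pi_J$ of $L^{-1}$. Since $h_k-\frac12\sum_{k'>k}h_{k'}=\frac12$,
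\begin{equation}\label{eqn:Pi}
\Pi l_i=0\quad(i\le m),\qquad \Pi\iota=I,\qquad \Pi e_{(a,b,k)}=h_k\,\iota^Tu_{ab}.
\end{equation}
The other nonzero off-diagonal entries of $L^{-1}$ lie within chains and equal $\frac12(3/2)^{k'-k-1}$, $k'>k$. Thus $\|L\|_{\max}\le1$ and $\|L^{-1}\|_{\max}\le1/\eps$, so that
\begin{equation}\label{eqn:norms}
\|L\|\le\eps^{-1},\qquad \|\Pi\|\le\|L^{-1}\|\le\eps^{-2},\qquad \|\pi_a\|\le\sqrt r/\eps.
\end{equation}

We now define the rows. Let
$$K=\eps^{-20},\qquad \CT=\{t\in\rho\Z:\ |t|\le\rho\eps^{-4}\}.$$
For $i=(a,b,k)$ with $a>b$, the $i$-th \emph{cluster} consists of the rows
\begin{equation}\label{eqn:cluster}
R_i(t)=\Big(1-\frac{Kt^2}2\Big)e_i+Kt\,\pi_a+\mu_kt\Big(o_b+\frac12e_i\Big),\qquad t\in\CT.
\end{equation}
The first two terms will perform the measurement, and the third the correction. For $a=b$ the cluster is the single row $R_i(0)=e_i$.

Let $H$ be the matrix formed by all the clusters, together with the rows $\iota f$, where $f$ runs over the rows of $F_{\nu-1}$. Write $L=UT$ with $U$ orthogonal and $T$ upper triangular, and set
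$$F_\nu=HU.$$
We have added at most $m|\CT|\le3\eps^{-5}$ rows. Any vector $\tilde R$ within distance $\delta_\nu$ of $R_i(t)$ satisfies
\begin{equation}\label{eqn:rows}
\|\tilde R-e_i-Kt\,\pi_a\|=O(\rho\eps^{-5}),\qquad \|Kt\,\pi_a\|\le\rho\eps^{-26}.
\end{equation}
In particular all rows of $F_\nu$ have norm at most $3/2$.

Let $\tilde F(I+Z_0)$ be a $\nu$-perturbation of $F_\nu$. With $\tilde H=\tilde FU^T$ and $Z=UZ_0U^T$ we have
$$\tilde F(I+Z_0)=\tilde H(I+Z)L\,T^{-1}.$$
Here $\|Z\|\le\rho$, and $\tilde H$ arises from $H$ by the same three operations, with the same tolerances, as $\tilde F$ from $F_\nu$. The number $|T_{rr}|$ is the distance from $o_J$ to the span of the other columns of $L$. By \eqref{eqn:chain} with $a=b=J$,
\begin{equation}\label{eqn:gain}
|T_{rr}|\le\eps\sqrt\ell.
\end{equation}
This will be the source of the growth. By Fact \ref{fact:schur}(ii), it remains to study an arbitrary run on $\tilde H(I+Z)L$.

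\subsection{The first $m$ steps measure the error}

\begin{lemma}\label{lemma:measure}
At each step $i=(a,b,k)\le m$ the pivot is nonzero, and the selected row is the perturbed copy of some $R_i(t_i)$. If $a>b$, then
\begin{equation}\label{eqn:measure}
t_i=\pi_a\cdot Zl_i+O(\rho).
\end{equation}
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:measure}) Suppose that the first assertion holds for all $j<i$, and let $\tilde R_j$ be the row of $\tilde H$ selected at step $j$. By Fact \ref{fact:schur}(i), step $i$ maximizes $|\tilde R\cdot x|$ over the remaining rows $\tilde R$ of $\tilde H$, where
$$x=(I+Z)w,\qquad w\in l_i+\Span(l_j:j<i),\qquad \tilde R_j\cdot x=0\quad(j<i).$$
By \eqref{eqn:Pi} we have $\Pi w=0$, and therefore
\begin{equation}\label{eqn:Pix}
\Pi x=\Pi Zw.
\end{equation}

We first locate $x$. Insert \eqref{eqn:rows} and \eqref{eqn:Pix} into the equation $\tilde R_j\cdot x=0$. This gives
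$$|w_j|=O\big(\rho+\rho^2\eps^{-26}+\rho\eps^{-5}\big)\|w\|=O(\rho\eps^{-5})\|w\|\qquad(j<i).$$
Write $w-l_i=\sum_{j<i}\gamma_jl_j$. Then $(w_j)_{j<i}=L_{[i-1],[i-1]}\gamma$, and the inverse of this block of $L$ is a block of $L^{-1}$. Hence \eqref{eqn:norms} gives $\|w-l_i\|=O(\rho\eps^{-9})\|w\|$. As $\|l_i\|\le1/\eps$, we conclude that
\begin{equation}\label{eqn:x}
\|w-l_i\|+\|x-l_i\|=O(\rho\eps^{-10}),\qquad \|x\|\le2/\eps.
\end{equation}

Next we compare the rows; here $o(1)$ refers to $\ell\to\infty$. By \eqref{eqn:rows} and \eqref{eqn:x}, a row from cluster $j$ has $\tilde R\cdot x=L_{ji}+o(1)$. We have $L_{ii}=1$, and $|L_{ji}|\le1/2$ for $j\ne i$. The perturbed copy of a row $\iota f$ has
$$|\tilde R\cdot x|\le\tfrac12\|f\|\|u_{ab}\|+o(1)\le\tfrac34+o(1).$$
An appended row has $|\tilde R\cdot x|\le2\eps$. No row of cluster $i$ has been selected yet. So the selected row comes from cluster $i$, and all rows of this cluster give positive values.

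Now let $a>b$. Completing the square in \eqref{eqn:cluster},
$$R_i(t)\cdot x=\mathrm{const}-\frac{Kx_i}2(t-t_*)^2,\qquad t_*=\frac1{x_i}\Big(\pi_a\cdot x+\frac{\mu_k}K\Big(o_b+\frac12e_i\Big)\cdot x\Big).$$
Since $(o_b+\frac12e_i)\cdot l_i=0$ and $\mu_k/K\le2\eps^{19}$, the second term in the bracket is $O(\rho)$ by \eqref{eqn:x}. By \eqref{eqn:Pix} and \eqref{eqn:x}, the first is $\pi_a\cdot Zl_i+O(\rho^2\eps^{-12})$. Also $|\pi_a\cdot Zl_i|\le\rho\eps^{-3}$ and $x_i=1+O(\rho\eps^{-10})$. Thus
$$t_*=\pi_a\cdot Zl_i+O(\rho),$$
and some point of $\CT$ lies within $\rho$ of $t_*$. Perturbing a row changes its value by at most $2\delta_\nu/\eps$. The selected parameter therefore satisfies
$$(t_i-t_*)^2\le\rho^2+O\Big(\frac{\delta_\nu}{\eps K}\Big)=O(\rho^2),$$
which proves \eqref{eqn:measure}.
\end{proof}

\subsection{The selected rows correct the error}

Let $\Delta$ be the $r\times r$ matrix whose $i$-th row is $\tilde R_i-e_i$ for $i\le m$, and whose last $J$ rows vanish. By \eqref{eqn:rows}, $\|\Delta\|=O(\rho\eps^{-27})$. Put
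$$V=(I+\Delta)^{-1}\iota,\qquad B=\Pi(I+Z)^{-1}V.$$
The columns of $V$ are a basis of the orthogonal complement of the $m$ selected rows. Moreover $\iota^TV=I$ and $\|V\|\le2$. Expanding the two inverses,
\begin{equation}\label{eqn:B}
B=I-\Pi Z\iota-\Pi\Delta\iota+O(\rho^2\eps^{-56})
\end{equation}
in operator norm. The remainder is $O(\rho)$, and $\|B-I\|=O(\rho\eps^{-29})$.

By Fact \ref{fact:schur}(i), the matrix left after $m$ steps is $\tilde H'X$. Here $\tilde H'$ consists of the unselected rows of $\tilde H$, and the $b$-th column of $X$ lies both in the range of $V$ and in $(I+Z)(o_b+\Span(l_i:i\le m))$. The second condition and \eqref{eqn:Pi} give $\Pi(I+Z)^{-1}X=I$. Hence $X=VB^{-1}$, and the matrix left after $m$ steps is
\begin{equation}\label{eqn:left}
(\tilde H'V)B^{-1}.
\end{equation}

The term $\Pi Z\iota$ in \eqref{eqn:B} is the amplified error, and it can have size $\rho/\eps$. The key point is that $\Pi\Delta\iota$ cancels it below the diagonal.

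\begin{lemma}\label{lemma:cancel}
For all $a>b$ we have $B_{ab}=O(r\rho)$.
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:cancel}) Let $i=(a,b,k)$ with $a>b$. By \eqref{eqn:Pi} and \eqref{eqn:cluster}, the output part of $R_i(t_i)-e_i$ is $t_i(Ko_a+\mu_ko_b)$. For $a=b$ it is zero. The perturbations of the selected rows contribute at most $\|\Pi\|\sqrt r\,\delta_\nu\le\rho$ to $\Pi\Delta\iota$. So \eqref{eqn:Pi} gives
$$\Pi\Delta\iota=\sum_{a>b}\sum_{k=1}^\ell h_k\,t_{(a,b,k)}\;\iota^T(o_b+\eps o_a)(Ko_a+\mu_ko_b)^T\iota+O(\rho).$$
The chain $(a,b)$ affects only the entries $(b,a)$, $(b,b)$, $(a,a)$ and $(a,b)$. Of these only $(a,b)$ is strictly below the diagonal. Using $\eps h_k\mu_k=c_k$, then \eqref{eqn:measure} and \eqref{eqn:chain}, we obtain for $a>b$
\begin{align*}
(\Pi\Delta\iota)_{ab}&=\sum_kc_k\,t_{(a,b,k)}+O(\rho)=\pi_a\cdot Z\sum_kc_k\,l_{(a,b,k)}+O(\rho)\\
&=-\pi_a\cdot Zo_b+\eps\,\pi_a\cdot Z(\mathbf 1_{ab}-o_a)+O(\rho).
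\end{align*}
The first term is $-(\Pi Z\iota)_{ab}$. The second is at most $r\rho$ in absolute value, by \eqref{eqn:norms}. The lemma follows from \eqref{eqn:B}.
\end{proof}

The errors on and above the diagonal are larger, but Fact \ref{fact:schur}(ii) makes them harmless.

\begin{proof}(of Proposition \ref{prop:induction}) Write $B=B_++B_-$, with $B_+$ upper triangular and $B_-$ strictly lower triangular. By Lemma \ref{lemma:cancel}, $\|B_-\|=O(r^2\rho)$. In particular $\|B_+-I\|\le1/2$. We can therefore write
$$B^{-1}=(I+Z')B_+^{-1},\qquad I+Z'=(I+B_+^{-1}B_-)^{-1}.$$
Since $r>\ell$ is large,
$$\|Z'\|=O(r^2\rho)\le r^3\rho=\rho_{\nu-1}.$$

The rows of $\tilde H'V$ are of three kinds.
\begin{itemize}
\item The perturbed copy of $\iota f$ gives a row within $2\delta_\nu=\delta_{\nu-1}$ of $f$, because $\iota^TV=I$ and $\|V\|\le2$.
\item An appended row gives a row of norm at most $2\eta_\nu=\eta_{\nu-1}$.
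\item An unselected row of cluster $i$ differs from $\tilde R_i$ by $O(\rho\eps^{-26})$, and $\tilde R_i$ is orthogonal to the columns of $V$. So it too gives a row of norm at most $\eta_{\nu-1}$.
\end{itemize}
Hence $(\tilde H'V)(I+Z')$ is a $(\nu-1)$-perturbation of $F_{\nu-1}$. The matrix \eqref{eqn:left} is obtained from it by multiplying on the right by $B_+^{-1}$, an upper triangular matrix with diagonal entries at least $1/2$. By the induction hypothesis and Fact \ref{fact:schur}(ii), the remaining $J$ pivots are nonzero, and the last has absolute value at least $\eps^{-(\nu-1)/2}/4$.

Finally we multiply by $T^{-1}$. By \eqref{eqn:gain}, the last pivot of the given $\nu$-perturbation has absolute value at least
$$\frac{\eps^{-(\nu-1)/2}}{4\eps\sqrt\ell}\ge\frac{\eps^{-\nu/2}}2.$$
This completes the induction.
\end{proof}

\begin{remark}
Theorem \ref{theorem:lower} also applies to approximate factorizations, however they are computed. Suppose that $\|P\hat L\hat U-Q\|_{\max}\le\delta$, where $P$ is a permutation matrix, $\hat U$ is upper triangular, and $\hat L$ is unit lower triangular with $\|\hat L\|_{\max}\le1$. These factors describe a run on $P\hat L\hat U$. Hence $\|\hat U\|_{\max}\ge\delta^{-c\log\log(1/\delta)}$.
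\end{remark}

\section{Randomly perturbed matrices: proof of Theorem \ref{theorem:upper}}\label{section:upper}

In this section constants may depend on $K_0$. The growth factor is invariant under scaling, so we work with
$$A=M+F,\qquad \|F\|\le\kappa:=16/\sigma.$$
Since $g(A)\le2^{n-1}$, we may assume that $n$ is large in terms of $D$ and $K_0$. By a \emph{fresh block} we mean the sum of a matrix of iid copies of $\xi$ and a deterministic matrix of norm at most $\kappa$.

\subsection{Overcrowding and bordered matrices}

We need a rectangular form of Theorem \ref{theorem:Ng} which does not depend on the ambient dimension. The proof follows the reduction to distances in \cite{Ng}.

\begin{lemma}\label{lemma:over}
Let $Y$ be a fresh block with $m\ge1$ rows, and let $V$ be a deterministic matrix with at most $q$ orthonormal columns. For every integer $d\ge\max(0,q-m)$,
$$\P\big(\tau_d(YV)>2\sqrt{mq}\big)\le C^q\exp\big(-c(d+1)(m-q+d+1)\big).$$
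\end{lemma}

\begin{proof}(of Lemma \ref{lemma:over}) Increasing $q$ only weakens the statement, so assume that $V$ has exactly $q$ columns. We may also assume $d<q$. Put $k=q-d-1$, so that $0\le k<m$. On the event in question $s_{k+1}(YV)<1/(2\sqrt m)$. Thus $\|y^TYV\|\le\|y\|/(2\sqrt m)$ on a subspace of $\R^m$ of dimension $m-k$. By Fact \ref{fact:volume}, there are $m-k$ rows of $YV$, each within distance $1/2$ of the span of the other $k$ rows.

Fix the choice of these $k$ rows and condition on them. Their span has codimension at least $d+1$ in $\R^q$. By Lemma \ref{lemma:smallball}, independence and a union bound, the probability is at most
$$\binom mk e^{-c(d+1)(m-k)}.$$
The binomial theorem gives $\binom mk\le(1-e^{-c/2})^{-k}e^{c(m-k)/2}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lemma:border}
Let $H$ be deterministic, and let $H'$ be obtained by appending to $H$ a fresh block $Y$ with $m\ge1$ rows. Let $q\ge0$ and $d\ge\max(0,q-m)$ be integers, and let $h\ge\max(m,q,2)$. Then
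$$1+\tau_d(H')\le\kappa h^4\big(1+\tau_q(H)\big)$$
outside an event of probability at most $C^qe^{-c(d+1)(m-q+d+1)}+2e^{-ch^4}$.
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:border}) Assume $\tau_q(H)<\infty$, and take $N$ and $V$ from Fact \ref{fact:tau}. Let $Y_0$ be the centered part of $Y$. By the triangle inequality, the subexponential norm of $\|Y_0N\|_{HS}^2$ is $O(m\|N\|_{HS}^2)$. Together with Lemma \ref{lemma:over}, this shows that outside an event of the stated probability
$$\tau_d(YV)\le2h,\qquad \|YN\|_{HS}\le(\kappa+h^{5/2})\,\tau_q(H).$$
Choose $N_1$ with $\rank(I-N_1YV)\le d$ and $\|N_1\|_{HS}\le2h$. Consider the block matrix $N'=(N-VN_1YN,\ VN_1)$. Since $NH=I-VV^T$,
$$I-N'H'=V(I-N_1YV)V^T,$$
which has rank at most $d$. So Fact \ref{fact:tau} gives
$$\tau_d(H')\le\tau_q(H)+2h\big(1+\|YN\|_{HS}\big).$$
It remains to note that $1+2h(\kappa+h^{5/2})\le\kappa h^4$.
\end{proof}

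\subsection{Taking square roots}

Let $P_k$ be the set of original indices of the first $k$ selected rows of $A$. It is determined by the first $k$ columns. Put
$$\Theta(q)=1+\max_{k\le n}\tau_q(A_{P_k,[k]}).$$
For a large constant $C_0$, let
$$q_\nu=\lceil C_0\,n^{2^{-\nu}}\log n\rceil,\qquad 0\le\nu\le S:=\lceil\log_2\log_2n\rceil.$$
Then $\Theta(q_0)=1$ and $q_S\le3C_0\log n$.

\begin{lemma}\label{lemma:sqrt}
For each $\nu<S$, with probability at least $1-n^{-\log n}$,
$$\Theta(q_{\nu+1})\le\kappa^2(2q_\nu)^8\,\Theta(q_\nu).$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:sqrt}) Write $q=q_\nu$, $h=2q$ and $j=\lfloor q_{\nu+1}/2\rfloor$. Then $j\le q$ and
\begin{equation}\label{eqn:j}
j^2\ge\frac{C_0}{18}\,q\log n.
\end{equation}
Fix $1\le k\le n$, and put $m=\min(k,q)$ and $P=P_{k-m}$. Either $m=q$ or $P$ is empty, so in both cases $1+\tau_m(A_{P,[k-m]})\le\Theta(q)$.

We first add columns. Given the first $k-m$ columns of $A$, the submatrix with rows $P$ and columns $k-m+1,\dots,k$ is a fresh block. Apply Lemma \ref{lemma:border} to the transposes, with $(m,j)$ in place of $(q,d)$. By \eqref{eqn:transpose},
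\begin{equation}\label{eqn:columns}
1+\tau_{m+j}(A_{P,[k]})\le\kappa h^4\,\Theta(q)
\end{equation}
outside an event of probability at most $p:=C^{2q}e^{-cj^2}+2e^{-cq^4}$.

We next add rows. Fix $R\subset[n]$ with $|R|=m$. Let $P^R$ be the set of the first $k-m$ rows selected when the rows in $R$ are barred from selection. The matrix $A_{P^R,[k]}$ depends only on the rows outside $R$, and given these rows $A_{R,[k]}$ is a fresh block. Lemma \ref{lemma:border}, with $(m+j,2j)$ in place of $(q,d)$, shows that
\begin{equation}\label{eqn:addrows}
1+\tau_{2j}(A_{P^R\cup R,[k]})\le\kappa h^4\big(1+\tau_{m+j}(A_{P^R,[k]})\big)
\end{equation}
outside an event of probability at most $p$.

By \eqref{eqn:j}, if $C_0$ is large then $n(1+n^q)p\le n^{-q}\le n^{-\log n}$. So we may assume that \eqref{eqn:columns} and \eqref{eqn:addrows} hold for all $k$ and $R$. Take $R=P_k\setminus P$. None of these rows is selected in the first $k-m$ steps, so barring them changes nothing, and $P^R=P$. Combining the two inequalities and using $2j\le q_{\nu+1}$ proves the lemma.
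\end{proof}

For large $n$ we have $\prod_{\nu<S}2q_\nu\le n^2(4C_0\log n)^S\le n^3$. Hence, with probability at least $1-Sn^{-\log n}$,
\begin{equation}\label{eqn:Theta}
\Theta(q_S)\le\kappa^{2S}n^{24}.
\end{equation}

\subsection{The last $O(\log n)$ steps}

Let $m=\lceil C_1\log n\rceil$, where $C_1$ is large in terms of $C_0$, $K_0$ and $D$. For $k>m$, add columns once more as in \eqref{eqn:columns}, now using Lemma \ref{lemma:border} with $q=q_S$, $d=0$ and $h=m$. With probability at least $1-n^{-D-1}$, we get for all $m<k\le n$
\begin{equation}\label{eqn:wide}
\tau_0\big((A_{P_{k-m},[k]})^T\big)\le\kappa m^4\,\Theta(q_S).
\end{equation}
By \eqref{eqn:xi}, we also have $\|A\|\le\kappa+n^2$ with probability at least $1-n^{-D-1}$. These events and \eqref{eqn:Theta} hold together with probability at least $1-n^{-D}$, and we now assume them.

After $k$ steps, each remaining row has the form $w^TA$, where $w$ records the row operations, and the first $k$ entries of $w^TA$ vanish. The growth factor is at most the largest $\ell_1$-norm of these vectors $w$. All multipliers are at most one in absolute value, so $\|w\|_1\le2^m$ if $k\le m$.

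Suppose that $k>m$, and let $P=P_{k-m}$. After step $k-m$, the coefficient vector of each remaining row, restricted to $P^c$, is a coordinate vector. Each further step at most doubles the largest $\ell_1$-norm of these restrictions. Therefore $\|w_{P^c}\|_1\le2^m$. On the other hand,
$$w_P^TA_{P,[k]}=-w_{P^c}^TA_{P^c,[k]}.$$
By \eqref{eqn:wide} it follows that $\|w_P\|\le\kappa m^4\Theta(q_S)\,2^m\|A\|$. Using \eqref{eqn:Theta}, we conclude that
$$g(A)\le2^m\Big(1+\sqrt n\,m^4\kappa^{2S+1}n^{24}(\kappa+n^2)\Big)\le n^C\sigma^{-2S-2}.$$
Since $S=O(\log\log n)$, this proves Theorem \ref{theorem:upper}.

\section{The smoothed growth factor: proof of Corollary \ref{cor:main}}\label{section:cor}

All upper bounds follow from Theorem \ref{theorem:upper}. For the lower bounds let $n$ be large. If $\sigma>e^{-\sqrt{\log n}}$, then the left side of \eqref{eqn:main} is at most one, and there is nothing to prove.

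Suppose that $\sigma\le e^{-\sqrt{\log n}}$. Put $\delta=\max(\sigma,1/n)^{1/2}$, and let $Q$ be the matrix of Theorem \ref{theorem:lower}. By \eqref{eqn:xi},
$$\P(\|\sigma M\|_{\max}>\delta)\le2n^2\exp\big(-1/(K_0^2\sigma)\big)=o(1).$$
Moreover $\log\log(1/\delta)\ge\frac13\log\log n$. So with probability $1-o(1)$, uniformly in $\sigma$,
$$g(Q+\sigma M)\ge\min(1/\sigma,n)^{c\log\log n}.$$
This gives the lower bounds in the first two statements. It also gives the necessity in the third, because the right side is bounded by a power of $n$ only if $\log(1/\sigma)=O(\log n/\log\log n)$.

\begin{thebibliography}{99}

\bibitem{BZ} J.~L.~Barlow and H.~Zha, \emph{Growth in Gaussian elimination, orthogonal matrices, and the 2-norm}, SIAM J. Matrix Anal. Appl. 19 (1998), 807--815.

\bibitem{HC} H.~He and G.~Cheng, \emph{The smallest singular value of a random sign matrix: the Spielman--Teng conjecture}, arXiv:2611.32090.

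\bibitem{HT} H.~Huang and K.~Tikhomirov, \emph{Average-case analysis of the Gaussian elimination with partial pivoting}, Probab. Theory Related Fields 189 (2024), 501--567.

\bibitem{vNG} J.~von Neumann and H.~H.~Goldstine, \emph{Numerical inverting of matrices of high order}, Bull. Amer. Math. Soc. 53 (1947), 1021--1099.

\bibitem{Ng} H.~H.~Nguyen, \emph{Random matrices: overcrowding estimates for the spectrum}, J. Funct. Anal. 275 (2018), 2197--2224.

\bibitem{PF} A.~R.~Polavarapu and M.~Fernandez V, \emph{Intermediate singular values of random matrices under second-moment and anti-concentration assumptions}, arXiv:2608.30722.

\bibitem{RV} M.~Rudelson and R.~Vershynin, \emph{Hanson--Wright inequality and sub-gaussian concentration}, Electron. Commun. Probab. 18 (2013), no.~82.

\bibitem{Sankar} A.~Sankar, \emph{Smoothed analysis of Gaussian elimination}, Ph.D. thesis, MIT, 2004.

\bibitem{SST} A.~Sankar, D.~A.~Spielman and S.-H.~Teng, \emph{Smoothed analysis of the condition numbers and growth factors of matrices}, SIAM J. Matrix Anal. Appl. 28 (2006), 446--476.

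\bibitem{ST} D.~A.~Spielman and S.-H.~Teng, \emph{Smoothed analysis of algorithms and heuristics: progress and open questions}, in Foundations of Computational Mathematics, Santander 2005, Cambridge Univ. Press, 2006, 274--342.

\bibitem{Szarek} S.~J.~Szarek, \emph{Condition numbers of random matrices}, J. Complexity 7 (1991), 131--149.

\bibitem{TS} L.~N.~Trefethen and R.~S.~Schreiber, \emph{Average-case stability of Gaussian elimination}, SIAM J. Matrix Anal. Appl. 11 (1990), 335--360.

\bibitem{Vavasis} S.~A.~Vavasis, \emph{Gaussian elimination with pivoting is P-complete}, SIAM J. Discrete Math. 2 (1989), 413--423.

\bibitem{W} J.~H.~Wilkinson, \emph{Error analysis of direct methods of matrix inversion}, J. Assoc. Comput. Mach. 8 (1961), 281--330.

\end{thebibliography}

\end{document}
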